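\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\X}{\mathcal X}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tK}{\widetilde K}

\begin{document}

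\begin{abstract}
Let $\check G$ be a simple, simply connected complex group. Its metaplectic dual at level one half is a group of the same type, whose split real form has a nonlinear double cover $\tG$. We prove that the category of all genuine $(\g,\tK)$-modules is the category of modules over a specialized Ext algebra of twisted intersection complexes on $\check G((t^2))\backslash\check G((t))$. These complexes are indexed by the genuine $\tK$-types, and their stalks give the $\tK$-multiplicities of genuine tempered representations. The construction is the same in every type, including $F_4$, and treats all infinitesimal characters at once.
\end{abstract}

\title{Langlands Duality for Split Nonlinear Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{Duality for Complex Groups}
The form of our results (Theorems \ref{mainA} and \ref{mainB}) is easiest to see for a complex simple group $\G$, regarded as a real group. Its $K$-types are the irreducible algebraic representations $V_\lambda$. Each $V_\mu$ is the lowest $K$-type of a unique irreducible tempered representation $I(\mu)$ with real infinitesimal character, and $[I(\mu):V_\lambda]$ is the multiplicity of the weight $\mu$ in $V_\lambda$. Lusztig \cite{L1} expressed this number using the affine Grassmannian of the dual group:
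\begin{equation}\label{lusztig}
[I(\mu):V_\lambda]=\sum_i\dim\mathcal H^i(\mathrm{IC}_\lambda)_{t^\mu}.
\end{equation}
Multiplicities in standard modules on one side are thus coefficients of irreducible objects on the other. Bezrukavnikov and Finkelberg \cite{BF} proved the underlying categorical statement. The Ext algebra of the $\mathrm{IC}_\lambda$, taken equivariantly for loop rotation, recovers the whole category of Harish-Chandra modules.

\subsection{Duality for Real Groups}
For linear real groups, Vogan \cite{V3} found a multiplicity duality one block at a time. It is the basis of the geometric Langlands classification of \cite{ABV} and of Soergel's categorical conjecture \cite{So}, \cite{BV}. Ben-Zvi and Nadler \cite{BZN} proposed a version in which all infinitesimal characters appear together. Chen and Yi have recently developed it on twisted loop symmetric spaces. They match orbits with tempered parameters \cite{CY1} and prove an abelian Satake equivalence \cite{CY2}, and Chen proves derived equivalences \cite{C1}, \cite{C2}. These papers, which concern linear groups, are the closest to the present one.

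For nonlinear groups, duality of blocks was established by Renard and Trapa for the metaplectic group \cite{RT}, by Adams and Trapa in the simply laced case \cite{AT}, and by Crofts in type $B$ of even rank \cite{Cr}. Each proof constructs a combinatorial bijection. Crofts asks for a uniform theory that includes $F_4$ and odd rank in type $B$, and for an extension of the Langlands formalism to nonlinear groups.

We give such a theory for split groups, at the level of categories. Theorem \ref{mainA} describes all genuine modules, with no condition on the infinitesimal character, by sheaves on a single space whose orbits are tempered Langlands parameters. Theorem \ref{mainB} is the corresponding version of \eqref{lusztig}. The space is the one used by Chen and Yi, and the new ingredient is a gerbe on it. The inclusion $\check G((t^2))\subset\check G((t))$ doubles the level of a central extension, so level one half descends to the quotient. We show that this twist corresponds to the nonlinear double cover.

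\subsection{Overview}
Section \ref{secPrelim} introduces the two sides and states the theorems. Section \ref{secAlg} studies an algebra $\A$ attached to the base orbit. The use of such algebras follows \cite{BFN} and \cite{C1}. In the linear case the classical limit is the ring of functions on $T^*(\G/\K)$. Here it is noncommutative outside type $C$.

Section \ref{secGroup} is the main step. We show that the classical limit of $\A$ is an Azumaya algebra on $T^*(\G/\K)$, whose fiber is the endomorphism algebra of a genuine $\tK$-type. No cocycle has to be computed, since Weyl group invariance leaves only one possibility. Section \ref{secIC} identifies the sheaves as intersection complexes, and Section \ref{secDual} computes their stalks.

\subsection{Future Directions}
We do not treat nonsplit groups, so our theorems do not contain those of \cite{AT} and \cite{Cr}. We expect the twisted local systems that are not used here to account for other real forms. In types $A_{4k-1}$, $B_{2k+1}$ and $D_{2k+1}$ the real group produced by duality is disconnected, as Crofts anticipated for type $B$. Reaching the simply connected form in these types should require a dual group that is not simply connected.

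\section{Preliminaries}\label{secPrelim}

\subsection{Notation}
Let $\check G$ be a simple, simply connected complex group of rank $r$, with maximal torus $\check T$, coroot lattice $Y$ and Weyl group $W$. Put $\mathfrak t=Y\otimes\C$. Normalize the invariant form by $(a,a)=2$ for short coroots $a$, and set
\[
X=\{y\in Y\mid (y,Y)\subset2\mathbb Z\},\qquad \Lambda=2Y\subset X.
\]
A superscript $+$ on a lattice denotes its dominant elements. Type $C$ always includes $A_1$ and $B_2$. We have $X=Y$ exactly in type $C$.

\begin{definition}
Let $\G$ be the connected semisimple group whose maximal torus $\T$ has character lattice $X$, and which has the root $2a$ or $a$ for each coroot $a$ of $\check G$, according as $(a,a)/2$ is odd or even.
\end{definition}

The groups $\G$ and $\check G$ have the same type. If $Q\subset P$ are the root and weight lattices of $\G$, then $X=Y\cap P$. Let $B=\T N$ be the Borel subgroup, $G$ the split real form, and $\K=\G^\theta$ the complexification of a maximal compact subgroup $K$. Here $\theta$ inverts $\T$, and $\g=\mathfrak k\oplus\mathfrak p$.

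The kernel of the simply connected cover $\G_{sc}\to\G$ is cyclic. Its order is odd except in the three families $A_{4k-1}$, $B_{2k+1}$, $D_{2k+1}$. Outside these families $G=G_{sc}$, which has a unique nonlinear double cover. Within them $G$ has two components. We then call a double cover nonlinear if its pullback to $G_{sc}$ is nonlinear.

\subsection{Genuine Modules}
Let $\tG$ be a nonlinear double cover of $G$. Write $U_\hbar(\g)$ for the graded algebra generated by $\g$ and a central element $\hbar$, all of degree two, with relations $xy-yx=\hbar[x,y]$. For a genuine finite-dimensional representation $\tau$ of $\tK$, put
\[
P_\hbar(\tau)=U_\hbar(\g)\otimes_{U_\hbar(\mathfrak k)}\tau[\hbar],
\]
where $x\in\mathfrak k$ acts on $\tau[\hbar]$ by $\hbar\tau(x)$. At $\hbar=1$ these are finitely generated projective generators of the category of genuine $(\g,\tK)$-modules.

Let $\eta$ be a highest weight of a $\tK$-type $\tau$, and let $v\in Y\otimes\mathbb R$ be the dominant conjugate of $\eta+2\rho_c$. Vogan's parameter $\lambda_a(\tau)$ is the projection of $v-\rho$ onto the dominant chamber \cite[\S\S1--2]{SV}. Put $\|\tau\|=|\lambda_a(\tau)|$. Neither taking the dominant conjugate nor projecting increases distances. Hence $\|\tau\|-|\eta|$ is bounded, and
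\begin{equation}\label{lipschitz}
\|\tau'\|\le\|\tau\|+|\lambda|\qquad\text{for }\tau'\subset\tau\otimes V_\lambda .
\end{equation}

\begin{theorem}[Vogan; \cite{V1}, \cite{V2}, {\cite[\S2]{SV}}]\label{vogan}
Let $\pi$ be an irreducible module with a lowest $\tK$-type $\delta$. Every $\tK$-type $\tau$ of $\pi$ satisfies $\|\tau\|\ge\|\delta\|$. On a suitable $\theta$-stable Cartan subalgebra the infinitesimal character of $\pi$ is $\lambda'+\nu$, where $\theta\lambda'=\lambda'$, $\theta\nu=-\nu$, and $\lambda'$ is conjugate to $\lambda_a(\delta)$. If $\nu=0$, then $\pi$ is the unique irreducible tempered representation $I(\delta)$ with real infinitesimal character and lowest $\tK$-type $\delta$.
\end{theorem}

The case of two components follows from the connected case by Clifford theory.

\subsection{The Parameter Space}
Put $L=\check G((t))$, $L^+=\check G[[t]]$, $L_\ev=\check G((t^2))$ and $L_\ev^+=L_\ev\cap L^+$. Let $L^-$ be the kernel of $\check G[t^{-1}]\to\check G$. Write $L^\mu=L^+t^\mu L^+$, with closure $L^{\le\mu}$, and use the same superscripts for $\Gr=L^+\backslash L$. The rotation group $\C^\times$ acts by $t\mapsto z^2t$.

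\begin{definition}
For $\gamma\in L$ write $\bar\gamma(t)=\gamma(-t)$. Let
\[
\X=\{x\in L\mid\bar xx=1\},
\]
with the right action $x\cdot g=\bar g^{-1}xg$ of $L$. An \emph{orbit} means an $L^+$-orbit. The orbit of $1$ is the closed subscheme $\cO_0=\{x\in\X\cap L^+\mid x(0)=1\}$.
\end{definition}

\begin{proposition}[{\cite[\S\S2, 3.1, 5.1]{CY2}}]\label{orbits}
The group $L$ is transitive on the points of $\X$. Each $\X\cap L^\mu$ is a finite union of orbits, all closed in it. Each of these contains a \emph{standard point}
\[
x=t^\mu n,\qquad n\in\check G,\quad n\mu=-\mu,\quad n^2=\mu(-1).
\]
The stabilizer of $x$ in $L^+\rtimes\C^\times$ has reductive part $C_x\times A_x$, where $C_x$ is the centralizer of $\mu$ and $n$, and $A_x=\{(z^\mu,z)\}$. The slice
\[
\mathcal W_x=\X\cap(L^-\cap xL^-x^{-1})x
\]
is of ind-finite type, is contracted to $x$ by $A_x$, and meets the orbit of $x$ only in $x$. The action map $\mathcal W_x\times L^+\to\X$ is formally smooth.
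\end{proposition}

The reference works in odd characteristic, and its arguments apply over $\C$. They take fixed points of $\gamma\mapsto\bar\gamma^{-1}$ in the usual double cosets and slices of $L$. The pair $(\mu,n)$ is a tempered Langlands parameter, given on the Weil group by $z\mapsto(z/|z|)^\mu$ and $j\mapsto n$.

\subsection{Twisted Sheaves}
Let $\widehat L\to L$ be the basic central extension by $\C^\times$, and consider the multiplicative $\{\pm1\}$-gerbe of its square roots. It is trivialized on $L^+$, where $\widehat L$ splits. It is also trivialized on $L_\ev$, where $\widehat L$ is the square of the basic extension of $L_\ev$. The trivializations agree on $L_\ev^+$ and respect rotation. The gerbe therefore descends to $L^+\backslash L/L^+$ and to $L_\ev\backslash L/L^+$.

The map
\[
p_\lambda:L_\ev^+\backslash L^{\le\lambda}\longrightarrow\X,\qquad g\longmapsto\bar g^{-1}g,
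\]
is projective and finitely presented, since its source is the subscheme of $\X\times\Gr^{\le\lambda}$ defined by $x\cdot g^{-1}\in\cO_0$. Every $\X\cap L^{\le\mu}$ lies in the image of some $p_\lambda$. By proper descent, gerbes and constructible complexes on $L_\ev\backslash L$ and on $\X$ are the same.

A \emph{twisted complex} is a constructible complex on the gerbe, with coefficients in $\overline{\mathbb Q}_\ell\cong\C$, on which $-1$ acts by $-1$. Twisted complexes will have bounded support and be equivariant for $L^+\rtimes\C^\times$. We write $\Hom^\bullet$ for the sum of the equivariant Ext groups. It is a module over
\[
R=H^\bullet_{\check G\times\C^\times}(\mathrm{pt})=\C[\mathfrak t]^W[\hbar],
\]
where $\hbar$ is the weight of $t$. Twisted complexes on $\Gr$ act on those on $\X$ by right convolution $*$.

\begin{theorem}[Twisted Satake]\label{satake}
There is a monoidal equivalence $V\mapsto\cS_V$ from $\mathrm{Rep}(\G)$ to twisted perverse sheaves on $\Gr$. It sends $V_\lambda$ to the intersection complex $\cS_\lambda$ on $\Gr^{\le\lambda}$, whose stalks and costalks lie in even degrees. If rotation equivariance is forgotten, the graded Ext groups are
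\[
\mathrm{Ext}^\bullet_{L^+}(\cS_V,\cS_{V'})=\Hom_\G(V,\Sym(\g)\otimes V'),
\]
compatibly with composition and tensor product.
\end{theorem}

The abelian equivalence is due to Finkelberg and Lysenko \cite{FL}, and parity to Lusztig \cite[\S5]{L2}. The derived monoidal statement is \cite[Corollary 1.14]{DLYZ}, which uses \cite{BF}.

Suppose a torus $A$ fixes a point $x$, and let $a\in\mathrm{Lie}\,A$. The \emph{localized stalk} is
\[
\Phi_{x,a}(\F)=H_A^\bullet(\F_x)\otimes_{H^\bullet_A(\mathrm{pt})}\C_a .
\]
Here $A$ is replaced by a finite cover if necessary, to trivialize the gerbe.

\subsection{Statement of Duality}
Let $\F_0$ be the constant sheaf on $\cO_0$, where the gerbe is trivial. We call a twisted complex the \emph{intersection complex} of a local system $\E$ on an orbit if its restriction to each slice is, up to shift, the intermediate extension of the restriction of $\E$.

\begin{theorem}\label{mainA}
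There are a nonlinear double cover $\tG$ of $G$ and twisted complexes $\F_\tau$ on $\X$, one for each genuine $\tK$-type $\tau$, with the following properties.
\begin{enumerate}
\item[(a)] We have $\F_0=\F_{\tau_0}$ for a $\tK$-type $\tau_0$ of dimension $[Y:X]^{1/2}$, and
\[
\F_\tau*\cS_V\cong\bigoplus_{\tau'}\F_{\tau'}^{\oplus[\tau\otimes V:\tau']}.
\]
\item[(b)] There are graded isomorphisms, compatible with composition,
\[
\Hom^\bullet(\F_\tau,\F_{\tau'})\cong\Hom_{U_\hbar(\g),\tK}(P_\hbar(\tau),P_\hbar(\tau')).
\]
They identify the action of $R$ with that of the center of $U_\hbar(\g)$.
\item[(c)] Each $\F_\tau$ is the intersection complex of an irreducible twisted local system $\E_\tau$ on an orbit $\cO_\tau$. The pairs $(\cO_\tau,\E_\tau)$ are distinct.
\end{enumerate}
In particular, the category of genuine $(\g,\tK)$-modules is equivalent to the category of nondegenerate right modules over
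\[
\bigoplus_{\tau,\tau'}\Hom^\bullet(\F_\tau,\F_{\tau'})\big/(\hbar-1).
\]
\end{theorem}

When $G$ is disconnected, the cover is specified in Section \ref{ssCover}.

\begin{theorem}\label{mainB}
The orbit $\cO_\tau$ lies in $L^\mu$ for $\mu=2\lambda_a(\tau)$. For genuine $\tK$-types $\delta$ and $\tau$,
\[
[I(\delta):\tau]=\sum_i\,[\mathcal H^i(\F_\tau)|_{\cO_\delta}:\E_\delta].
\]
The degrees $i$ that contribute have a parity depending only on $\delta$. No local systems other than the $\E_\delta$ occur in the cohomology of $\F_\tau$ along an orbit.
\end{theorem}

Thus $[I(\delta):\tau]$ is, up to sign, the coefficient of the standard sheaf $j_!\E_\delta$ in the class of $\F_\tau$.

\section{The Algebra of the Base Orbit}\label{secAlg}

\subsection{Loop Rotation}
Put $\F_V=\F_0*\cS_V$.

\begin{definition}
Define graded rational $\G$-modules $\mathcal U$ and $\A$ by
\[
\Hom_\G(V,\mathcal U)=\Hom^\bullet(\cS_V,\cS_0),\qquad
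\Hom_\G(V,\A)=\Hom^\bullet(\F_V,\F_0).
\]
Both are associative $\G$-algebras under $ab=b\circ(a*1)$. Convolution with $\F_0$ gives a homomorphism $\iota:\mathcal U\to\A$.
\end{definition}

We have $\mathcal U^\G=\A^\G=R$. Since $\mathrm{Rep}(\G)$ is rigid,
\begin{equation}\label{free}
\Hom^\bullet(\F_V,\F_{V'})=\Hom_{\A,\G}(\A\otimes V,\A\otimes V'),
\end{equation}
where the right side consists of maps of equivariant left modules. The same formula holds for $\cS_V$ and $\mathcal U$. The next statement is the twisted form of a theorem of \cite{BF}; see also \cite{Si}. We deduce it from Theorem \ref{satake}.

\begin{proposition}\label{rotation}
We have $\mathcal U\cong U_\hbar(\g)$, and
\begin{equation}\label{moment}
\iota(x)a-a\iota(x)=\hbar\,x\cdot a\qquad(x\in\g,\ a\in\A).
\end{equation}
At $\hbar=1$ the identification $\mathcal U^\G=R$ is the Harish-Chandra isomorphism, up to $\xi\mapsto-\xi$.
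\end{proposition}

\begin{proof}
By parity, $\mathcal U$ is free over $\C[\hbar]$ with $\mathcal U/\hbar=\Sym(\g)$. Its degree two part is $\g\oplus\C\hbar$, which gives a class $u:\cS_\g\to\cS_0[2]$. Identify $\g\otimes V$ with $V\otimes\g$. Then $u*1_V$ and $1_V*u$ agree modulo $\hbar$, so they differ by $\hbar\beta_V$ for a $\G$-map $\beta_V:\g\otimes V\to V$. These maps are natural in $V$ and satisfy the Leibniz rule. By Tannaka duality and Schur's lemma, $\beta_V$ is a fixed scalar $\kappa$ times the action map. Thus $1_V*u$ corresponds to
\begin{equation}\label{right}
m\otimes x\longmapsto xm-\kappa\hbar\,x\cdot m\qquad(m\in\mathcal U\otimes V).
\end{equation}
If $\kappa=0$, then $z*1_V=1_V*z$ for all $z\in R$. This is false, because on the stalk of $\cS_\lambda$ at $t^\lambda$ the two actions differ by translation by $\hbar\lambda$. Rescale $u$ so that $\kappa=1$. This proves \eqref{moment}, in $\A$ and in $\mathcal U$, and the PBW theorem gives $\mathcal U=U_\hbar(\g)$.

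Now set $\hbar=1$. Comparison with the Harish-Chandra isomorphism gives an automorphism $\phi$ of $\mathfrak t/W$. By \eqref{right}, the $\cS_V$ correspond to the free Harish-Chandra bimodules $U(\g)\otimes V$. The dual of the localized stalk at $t^\lambda$, for the rotation group, therefore defines a bimodule. Its smallest $\G$-type is $V_\lambda$, and its two central characters are $\phi(0)$ and $\phi(\pm\lambda)$. The central characters of an irreducible bimodule with smallest type $V_\lambda$ have representatives differing by $\lambda$ \cite{Du}. By Zariski density there is a fixed $\eta$ with $\phi(\xi)=W(\eta\pm\xi)$ for all $\xi$. The function $(\eta\pm\xi,\eta\pm\xi)$ is then $W$-invariant, so $\eta=0$.
\end{proof}

\subsection{Filtration by Orbits}

\begin{proposition}\label{filtration}
The algebra $\A$ is free over $R$ and lies in even nonnegative degrees. Moreover
\[
\A_0\cong\bigoplus_{\lambda\in\Lambda^+}V_\lambda,\qquad\A=\iota(\mathcal U)\A_0 .
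\]
\end{proposition}

\begin{proof}
Let $\Gr_\ev=L_\ev^+\backslash L_\ev\subset\Gr$. By base change, the stalk of $\F_V$ at $1$ is $R\Gamma(\Gr_\ev,\cS_V)$. Adjunction gives
\begin{equation}\label{dualizing}
\Hom_\G(V,\A)=\Hom^\bullet_{L_\ev^+\rtimes\C^\times}(\cS_V|_{\Gr_\ev},\omega_{\Gr_\ev}),
\end{equation}
where $\omega$ is the dualizing complex. Filter $\omega$ by closed unions of $L^+_\ev$-orbits. These orbits are the intersections $O^\lambda=\Gr_\ev\cap\Gr^\lambda$ for $\lambda\in\Lambda^+$. If $d_\lambda=\dim\Gr^\lambda$, then $\dim O^\lambda=d_\lambda/2$, so
\[
\omega_{O^\lambda}=\C[d_\lambda]=\cS_\lambda|_{O^\lambda}.
\]
The stabilizers of $t^\lambda$ in $L^+_\ev\rtimes\C^\times$ and $L^+\rtimes\C^\times$ have the same connected reductive part. Hence the contribution of $O^\lambda$ to \eqref{dualizing} is
\begin{equation}\label{piece}
\Hom^\bullet(\cS_V|_{\Gr^\lambda},\cS_\lambda|_{\Gr^\lambda}).
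\end{equation}
This is even and free over $R$, so the connecting maps vanish. By the support condition for intersection complexes, it lies in nonnegative degrees and its degree zero part is $\Hom_\G(V,V_\lambda)$. This proves all but the last assertion.

Let $a_\lambda:V_\lambda\to\A_0$ be the resulting inclusion. In \eqref{dualizing} it is supported on the closure of $O^\lambda$, and it is an isomorphism on $O^\lambda$. By parity, $\Hom^\bullet(\cS_V,\cS_\lambda)$ surjects onto \eqref{piece}. Therefore the classes $a_\lambda\circ(1*h)$ with $h\in\Hom^\bullet(\cS_V,\cS_\lambda)$ span that graded piece. They take values in $\iota(\mathcal U)\A_0$.
\end{proof}

\subsection{The Generic Fiber}
Put $\bar\A=\A/\hbar$ and $\bar R=R/\hbar$. By \eqref{moment}, the image of $\Sym(\g)$ is central in $\bar\A$. For generic $\xi\in\mathfrak t$, set $\A_\xi=\bar\A\otimes_{\bar R}\C_\xi$. Let $f_\lambda$ be a highest weight vector of $V_\lambda\subset\A_0$.

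\begin{proposition}\label{generic}
We have $\A_\xi=\Ind_\T^\G E$, where $E=\bigoplus_{\lambda\in\Lambda}\C e_\lambda$ is a twisted group algebra and the $e_\lambda$ have distinct $\T$-weights. The commutator $c(\lambda,\mu)=e_\lambda e_\mu e_\lambda^{-1}e_\mu^{-1}$ is $W$-invariant and takes values $\pm1$. The map $\A_0\to\A_\xi$ is injective, and
\[
f_\lambda f_\mu=c(\lambda,\mu)f_\mu f_\lambda\ne0 .
\]
\end{proposition}

\begin{proof}
Apply the localization theorem for $\check T$ to \eqref{dualizing}. The fixed points of $\Gr_\ev$ are the $t^\lambda$ with $\lambda\in\Lambda$. Hence $\A_\xi=\bigoplus\mathcal L_\lambda$, where
\[
\Hom_\G(V,\mathcal L_\lambda)=\Phi_\lambda(V)^*,\qquad\Phi_\lambda(V)=\Phi_{t^\lambda,\xi}(\cS_V).
\]
Localization in the fibers of the convolution map gives
\[
\Phi_\nu(V\otimes V')=\bigoplus_{\lambda+\mu=\nu}\Phi_\lambda(V)\otimes\Phi_\mu(V').
\]
The product in $\A$ is computed by restricting to the locus where the intermediate point also lies in $\Gr_\ev$. So the product of $a\in\Phi_\lambda(V)^*$ and $b\in\Phi_\mu(V')^*$ is the functional $a\otimes b$ on the summand $(\lambda,\mu)$, up to a sign from the gerbe. In particular $0\ne\mathcal L_\lambda\mathcal L_\mu\subset\mathcal L_{\lambda+\mu}$.

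The central subalgebra $\mathcal L_0$ is the fiber of $\Sym(\g)$ at $\xi$, namely $\C[\G/\T]$. Thus $\A_\xi=\Ind_\T^\G E$ for a $\Lambda$-graded algebra $E$ with $E_0=\C$ and $E_\lambda E_{-\lambda}\ne0$. Choose $e\in E_\lambda$ and $e'\in E_{-\lambda}$ with $ee'=1$. Then $e'e$ is a nonzero idempotent of $\C$, so $e$ is a unit and spans $E_\lambda$. Its $\T$-weight is additive in $\lambda$. It is nonzero for $\lambda\ne0$, because $\mathcal L_\lambda^\G=0$.

The components of $f_\lambda$ in $\bigoplus\mathcal L_\nu$ are indexed by points of the convex hull of $W\lambda$. The component at each vertex is nonzero, since $a_\lambda$ is the fundamental class on $O^\lambda$. This gives injectivity, and it shows that $f_\lambda f_\mu$ has a nonzero component at each $w(\lambda+\mu)$. The vectors $f_\lambda f_\mu$ and $f_\mu f_\lambda$ are proportional because $\A_0$ is multiplicity free. Their ratio is $c(w\lambda,w\mu)$ for every $w$, so $c$ is $W$-invariant. Finally, for a coroot $a$,
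\[
c(2a,\mu)=c(-2a,s_a\mu)=c(2a,\mu)^{-1}.\qedhere
\]
\end{proof}

Consequently $\A_\xi$ is a domain satisfying a polynomial identity. So is its subalgebra $\A_0$. The algebra $\bar\A$ is also a domain, since it is free over $\bar R$ and its generic fibers are domains. Let $\Gamma\subset\Lambda$ be the radical of $c$. It has finite index.

\section{Recovering the Nonlinear Group}\label{secGroup}

\subsection{The Center}
Let $Z$ be the center of $\A_0$ and $F$ its fraction field. By Posner's theorem, $D=\A_0\otimes_ZF$ is a central division algebra over $F$, of some dimension $d^2$.

\begin{lemma}\label{center}
We have $Z=\bigoplus_{\lambda\in\Gamma^+}V_\lambda$. The reduced trace of $D$ maps $\A_0$ into $Z$.
\end{lemma}

\begin{proof}
The reduced norm of $f_\lambda$ is a $B$-eigenvector in $F$ of weight $d\lambda$. Its ideal of denominators is $B$-stable, so it contains some $f_\mu\in Z$. By multiplicity one, $f_\mu\mathrm{Nrd}(f_\lambda)$ is proportional to $f_\mu f_\lambda^d$. Hence $f_\lambda^d$ is central.

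Conjugation by $f_\lambda$ is therefore an automorphism of finite order of $\A_0[f_\lambda^{-d}]$ that commutes with $N$. Each of its nonzero eigenspaces contains an $N$-fixed vector, so its eigenvalues are the numbers $c(\lambda,\mu)$. Thus $f_\lambda$ is central exactly when $\lambda\in\Gamma$. Otherwise $f_\lambda$ is conjugate to $-f_\lambda$ and has trace zero. Both assertions now follow by $\G$-equivariance.
\end{proof}

So $\Sigma=\Spec Z$ is an affine spherical variety. For regular $\lambda\in\Gamma^+$, the local structure theorem \cite[\S4]{Ti} identifies the open set $f_\lambda\ne0$ with $N\times\Spec\C[\Gamma]$. This is the open $B$-orbit, and $\dim\Sigma=\dim B$. Let $\G/H$ be the open $\G$-orbit. Let $\mathcal Z\subset\bar\A$ be the central subalgebra generated by $Z$ and $\iota(\g)$.

\begin{proposition}\label{azumaya}
We have $\Sigma=\G/H$ and $\mathcal Z=\C[T^*(\G/H)]$. The algebra $\A_0$ is Azumaya over $Z$, and $\bar\A=\A_0\otimes_Z\mathcal Z$.
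\end{proposition}

\begin{proof}
Since $\bar\A=\A_0\mathcal Z$ and $D$ is central simple, $\bar\A\otimes_ZF=D\otimes_Z\mathcal Z$. By Lemma \ref{center}, the reduced trace divided by $d$ gives a $\mathcal Z$-linear projection $\bar\A\to\mathcal Z$. The fiber of $\mathcal Z$ at $\xi$ therefore embeds in the center of $\A_\xi$, which has Krull dimension $\dim\G$. Hence
\[
\dim\mathcal Z\le\dim\G+r=2\dim\Sigma .
\]

The variety $\Spec\mathcal Z$ is an irreducible closed subvariety of $\Sigma\times\g^*$ containing $\Sigma\times0$. For $f\in Z$, the derivation $\hbar^{-1}[\,\cdot\,,f]$ of $\bar\A$ kills $Z$ and sends $\iota(x)$ to $x\cdot f$. The fiber of $\Spec\mathcal Z$ over $y\in\Sigma$ is thus stable under translation by $\g_y^\perp$. It follows that $\Spec\mathcal Z$ contains $T^*(\G/H)$. By dimension, it is the closure of $T^*(\G/H)$.

Suppose that $\Sigma\ne\G/H$, and let $I\subset Z$ be the ideal of the complement. Proposition \ref{generic} shows that $\A_\xi$ has no proper nonzero $\G$-stable ideal, so $I\A_\xi=\A_\xi$. Taking invariants and applying the projection gives a nonzero element
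\[
q\in\Sym(\g)^\G\cap I\mathcal Z .
\]
Choose an arc in $\Sigma$ with generic point in $\G/H$ and closed point in the complement. Fix $\lambda\in\Gamma^+$. After a general translation of the arc, $f_\lambda$ has the least order of vanishing along it among the elements of $V_\lambda$. The covector $x\mapsto(x\cdot f_\lambda)/f_\lambda$ then lifts the arc to $\Spec\mathcal Z$. It restricts to $\lambda$ on $\mathrm{Lie}\,B$, so $q$ has the constant value $q(\lambda)$ on the lift. But $q$ vanishes at the closed point. Thus $q$ vanishes on $\Gamma^+$, which forces $q=0$, a contradiction.

Finally, $\A_0$ is now an equivariant bundle of algebras on $\G/H$. It is generically Azumaya, hence Azumaya. This also gives the tensor decomposition.
\end{proof}

\subsection{The Symmetric Subgroup}

\begin{proposition}\label{symmetric}
We have $c(2y,2y')=(-1)^{(y,y')}$ and $\Gamma=2X$. The group $H$ is conjugate to $\K$.
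\end{proposition}

\begin{proof}
The group $H$ is reductive because $\G/H$ is affine. It is spherical, and $\dim H=\dim N$. Since $\bar\A^\G=\Sym(\g)^\G$, there is only one $H$-invariant quadratic form on $\mathfrak h^\perp$ up to scalar.

By Kr\"amer's classification \cite{Kr}, a reductive spherical subalgebra of dimension $\dim N$ in a simple Lie algebra is conjugate to $\mathfrak k$, or is one of
\[
\mathfrak{sp}_{2n}\subset\mathfrak{sl}_{2n+1}\quad(n\ge1),\qquad
\mathfrak{gl}_n\subset\mathfrak{so}_{2n+1}\quad(n\ge2).
\]
In these two cases $H$ normalizes the intermediate subalgebra $\mathfrak{gl}_{2n}$ or $\mathfrak{so}_{2n}$. This splits $\mathfrak h^\perp$ orthogonally and gives two independent quadratic invariants. We may therefore assume $\mathfrak h=\mathfrak k$.

We use two standard facts about split symmetric spaces \cite[\S26]{Ti}. A group $H$ between $\K^0$ and its normalizer is determined by the weight lattice of $\G/H$, which lies between $2Q$ and $2P$. For $H=\K$ this lattice is $2X$. Put $c'(y,y')=c(2y,2y')$. We thus know that the radical of $c'$ lies between $Q$ and $P$, and it remains to compute $c'$.

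\smallskip\noindent\textbf{Case I.} Suppose the type is not $C$. For a simple coroot $a_i$ of $\check G$, with root $\alpha_i$, invariance gives
\[
c'(a_i,y')^{\alpha_i(y)}=c'(a_i,y)^{\alpha_i(y')}.
\]
Each $\alpha_i$ takes an odd value on $Y$, so $c'(a_i,y)=\epsilon_i^{\alpha_i(y)}$ for a sign $\epsilon_i$. A single or triple edge of the Dynkin diagram forces $\epsilon_i=\epsilon_j$. A double edge forces $\epsilon_i=1$ at its long coroot. There is thus at most one nontrivial possibility for $c'$, and $(-1)^{(y,y')}$ is one. The trivial possibility is excluded because $Y\not\subset P$.

\smallskip\noindent\textbf{Case II.} In type $C$ we have $Y=\mathbb Z^n$, and $c'$ takes the same value $\epsilon$ on all pairs of distinct basis vectors. Their differences lie in $Q$, hence in the radical. So $\epsilon=1$, as required.
\end{proof}

\subsection{The Cover}\label{ssCover}
Let $\mathfrak m\subset Z$ be the ideal of the base point of $\G/\K$. The quotient $\A_0/\mathfrak m\A_0$ is a matrix algebra with an action of $\K$. Let $\tau_0$ be its simple right module, a projective representation of $\K$.

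By Proposition \ref{azumaya}, $\A/\mathfrak m\A$ is free over $\C[\hbar]$, with reduction
\begin{equation}\label{fiber}
(\A_0/\mathfrak m\A_0)\otimes\Sym(\g/\mathfrak k).
\end{equation}
For $x\in\mathfrak k$ we therefore have $\iota(x)\equiv\hbar\psi(x)$ modulo $\mathfrak m\A$, for a unique $\K$-map $\psi:\mathfrak k\to\A_0/\mathfrak m\A_0$. Equation \eqref{moment} gives $[\psi(x),a]=x\cdot a$. Taking $a=\psi(x')$ shows that $\psi$ is a Lie algebra homomorphism. So $v\mapsto-v\psi(x)$ makes $\tau_0$ a $\mathfrak k$-module, lifting the projective action.

\begin{lemma}\label{genuine}
We have $(\dim\tau_0)^2=[Y:X]$. Outside type $C$, $\tau_0$ is a genuine irreducible representation of $\tK$ for a nonlinear double cover $\tG$.
\end{lemma}

\begin{proof}
The open $B$-orbit is $B/\T[2]$. The $N$-invariant sections of $\A_0$ on it contain each weight of $\Lambda$ once. Hence $\End(\tau_0)$ is the sum of the characters of $\T[2]$ in $\Lambda/2X$, each taken once. This gives the dimension. Since $\Lambda\cap2P=2X$, these characters remain distinct on $\T_{sc}[2]$. The abelian group $\T_{sc}[2]\subset\K_{sc}$ therefore acts irreducibly in the projective representation $\tau_0$.

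Outside type $C$ we have $\dim\tau_0>1$, so $\tau_0$ does not integrate to $\K_{sc}$. The fundamental group of $\K_{sc}$ has order two, so $\tau_0$ is a genuine representation of its double cover. This finishes the proof when $G$ is connected.

In the three remaining families, the kernel of $\K_{sc}\to\K^0$ has order two. Its generator is a product of an even number of elements $m_\alpha=\alpha^\vee(-1)$ for orthogonal long roots. There are $2k$ factors in type $A_{4k-1}$, and two in types $B$ and $D$. The lifts of these factors commute and have square $-1$ \cite[Lemma 4.8]{ABPTV}. Hence $\tau_0\otimes\tau_0$ descends to $\K^0$. As $\K^0$ is semisimple of index two, the projective action of $\K$ on $\tau_0\otimes\tau_0$ lifts to a linear action $\pi$. The group
\[
\{(k,g)\in\K\times GL(\tau_0)\mid g\otimes g=\pi(k)\}
\]
is the required double cover. It extends to a cover of $G$, since $K\subset G$ is a homotopy equivalence.
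\end{proof}

In type $C$ we have $\K=GL_n$ and $\tau_0=\det^\chi$ for some $\chi\in\C$. Until Proposition \ref{typeC}, genuine representations in this type will mean algebraic representations of $\K$ tensored with $\det^\chi$.

\begin{proof}[Proof of Theorem \ref{mainA}(a) and (b)]
For an equivariant left $\A$-module $M$, set $\Psi(M)=\tau_0\otimes_{\A_0}M$. By \eqref{moment}, the operators
\[
x\star m=\hbar\,x\cdot m-\iota(x)m
\]
commute with $\A$ and define an action of $U_\hbar(\g)$ on $\Psi(M)$. By the definition of $\psi$, their restriction to $\mathfrak k$ is $\hbar$ times the differential of the diagonal action of $\tK$.

The resulting map $P_\hbar(\tau_0)\to\Psi(\A)$ is an isomorphism modulo $\hbar$ by \eqref{fiber}, and hence an isomorphism. It follows that
\[
\Psi(\A\otimes V)=P_\hbar(\tau_0)\otimes V=P_\hbar(\tau_0\otimes V).
\]
Equivariant sheaves on $\G/\K$ are determined by their fibers, so
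\begin{align*}
\Hom_{\A,\G}(\A\otimes V,M)&=\Hom_\K(V,M/\mathfrak mM)\\
&=\Hom_{\tK}(\tau_0\otimes V,\Psi(M)).
\end{align*}
Together with \eqref{free}, this shows that $\F_V\mapsto P_\hbar(\tau_0\otimes V)$ is fully faithful and compatible with $\mathrm{Rep}(\G)$. By \eqref{right}, right convolution with $u$ becomes the action $-x\star$. Hence $R$ acts through the center of $U_\hbar(\g)$, with the normalization of Proposition \ref{rotation}.

Every genuine $\tK$-type $\tau$ occurs in some $\tau_0\otimes V$, because $\tau_0^*\otimes\tau$ is a representation of the reductive subgroup $\K\subset\G$. Define $\F_\tau$ to be the corresponding direct summand of $\F_V$.
\end{proof}

\subsection{The Metaplectic Group}
The equivalence just proved lets us construct modules from points of $\X$.

\begin{definition}\label{stalkmodule}
Suppose a torus $A\subset L^+\rtimes\C^\times$ fixes $x\in\X$, and let $a\in\mathrm{Lie}\,A$ satisfy $\hbar(a)=1$. The \emph{stalk module} $M_{x,a}$ is the genuine module determined by the functorial identity
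\[
\Hom_{\g,\tK}(P_1(\tau),M_{x,a})=\Phi_{x,a}(\F_\tau)^* .
\]
\end{definition}

\begin{proposition}\label{typeC}
In type $C$ we have $\chi=\pm\frac12$. Thus the modules above are exactly the genuine modules for $Mp(2n,\mathbb R)$.
\end{proposition}

\begin{proof}
Let $V=V^+\oplus V^-$ be the standard representation of $\G$, decomposed under $GL_n$. Its highest weight is the first basis vector $\varepsilon_1$ of $Y$. Since $V$ does not occur in $\mathcal U$, the stalks of $\cS_V$ vanish off $\Gr^{\varepsilon_1}$. In the copy of $SL_2((t))$ with coroot $\varepsilon_1$, put
\[
g=\frac1{\sqrt2}\begin{pmatrix}1&t\\-t^{-1}&1\end{pmatrix},\qquad
x=\bar g^{-1}g=\begin{pmatrix}0&t\\-t^{-1}&0\end{pmatrix}.
\]
Let $T'$ be the torus generated by $\varepsilon_2,\dots,\varepsilon_n$. Take $A=T'\times A_x$ and a generic $a$ with $\hbar(a)=1$.

The stalk $(\F_V)_x$ is the cohomology of $\cS_V$ on the set of $L^+g'$ with $x\cdot g'^{-1}\in\cO_0$. The $T'$-fixed points of $\Gr^{\varepsilon_1}$ are the $t^{\pm\varepsilon_j}$ with $j>1$, which are not in this set, and the points of the Grassmannian of $SL_2$. A point of the latter kind in the set has the form $L^+hg$ with $h\in SL_2((t^2))$. Separating even and odd powers of $t$ shows that $hg$ has at most simple poles only if $h$ is regular. So $L^+g$ is the only fixed point that contributes, and $\Phi_{x,a}(\F_V)$ is one-dimensional. Since $g$ commutes with $A$, the endomorphisms $z*1$ and $1*z$ agree on it for all $z\in R$.

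Consequently the space of maps
\[
\varphi:P_1(\tau_0)\otimes V=P_1(\tau_0\otimes V^+)\oplus P_1(\tau_0\otimes V^-)\longrightarrow M_{x,a}
\]
is one-dimensional. A nonzero $\varphi$ vanishes on one summand, say the one for $V^\mp$. It also satisfies $\varphi\circ(\Delta C-C\otimes1)=0$, where $C$ is the Casimir element.

Normalize $C$ so that the $\varepsilon_j$ are orthonormal. It acts on $V$ by $2n+1$, and its $\mathfrak k$-part acts by $n$. Let $x_i,x^i$ be dual bases of $\mathfrak p$. For $v\in V^\pm$,
\begin{multline*}
(\Delta C-C\otimes1)(1\otimes v)\\
=\bigl(2n+1\pm2\chi-2(n+1)\bigr)(1\otimes v)+2\sum_ix_i(1\otimes x^iv).
\end{multline*}
The last sum is killed by $\varphi$, because $x^iv\in V^\mp$. Therefore $\pm2\chi=1$.
\end{proof}

\section{Intersection Complexes}\label{secIC}

\subsection{Restriction to Slices}
Although $\X$ is infinite-dimensional, we need the decomposition theorem only for maps of varieties.

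\begin{lemma}\label{pure}
The restriction of $\F_\tau$ to a slice is a sum of shifted simple perverse sheaves. If $i$ is the inclusion of an orbit, the map $i^!\F_\tau\to i^*\F_\tau$ commutes with restriction to slices. Its source and target are sums of shifted equivariant local systems.
\end{lemma}

\begin{proof}
These properties pass to summands, so consider $\F_{V_\lambda}=p_{\lambda*}\cS_\lambda$. The base change $\widetilde{\mathcal W}$ of $p_\lambda$ to $\mathcal W_x$ is of finite type and projective over $\mathcal W_x$. By Proposition \ref{orbits}, the map
\[
\widetilde{\mathcal W}\longrightarrow L_\ev^+\backslash L^{\le\lambda}/L^+
\]
is formally smooth. After replacing $L_\ev^+$ by a finite-dimensional quotient through which it acts, we obtain a smooth map to a stack of finite type. The pullback of $\cS_\lambda$ to $\widetilde{\mathcal W}$ is thus a sum of shifted intersection complexes of geometric origin. The gerbe is trivial on bounded parts of the slice, which are contractible. The decomposition theorem now gives the first assertion.

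The map $i^!\to i^*$ is the proper pushforward of the corresponding map for the preimage of the orbit. That preimage is pulled back from a locally closed substack of the finite type stack above. The second assertion follows by smooth and proper base change.

The complex on $\mathcal W_x$ is pure, and $A_x$ contracts the slice to $x$. Its stalk and costalk at $x$ are therefore pure. By weights, their equivariant cohomology groups for $C_x^0\times A_x$ are free over the equivariant cohomology of a point. This is equivalent to the last assertion.
\end{proof}

\subsection{Supports}

\begin{lemma}\label{surjective}
For an open union of orbits $U$, the restriction map
\[
\Hom^\bullet(\F_\tau,\F_{\tau'})\longrightarrow\Hom^\bullet(\F_\tau|_U,\F_{\tau'}|_U)
\]
is surjective.
\end{lemma}

\begin{proof}
Remove closed orbits from the supports one at a time. By the long exact sequence, it suffices to show for each orbit that
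\[
\Hom^\bullet(i^*\F_\tau,i^!\F_{\tau'})\longrightarrow\Hom^\bullet(i^*\F_\tau,i^*\F_{\tau'})
\]
is injective. By Lemma \ref{pure}, the source is torsion free over $H^\bullet_{C_x\times A_x}(\mathrm{pt})$, and the map can be computed on $\mathcal W_x$. Its kernel is torsion by the localization theorem, since $A_x$ has no fixed point on $\mathcal W_x\setminus\{x\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}(c)]
By part (b), $\Hom^k(\F_\tau,\F_{\tau'})$ vanishes for $k<0$ and equals $\Hom_{\tK}(\tau,\tau')$ for $k=0$. By Lemma \ref{surjective}, every nonzero restriction $\F_\tau|_U$ is indecomposable. Choose $U$ to meet the support only in its maximal orbits. Lemma \ref{pure} then shows that there is one maximal orbit $\cO_\tau$, on which $\F_\tau$ is a shifted irreducible local system $\E_\tau$. If $\tau$ and $\tau'$ gave the same pair, Lemma \ref{surjective} would give a nonzero morphism of degree at most zero in one direction. Hence $\tau=\tau'$.

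Suppose the restriction of $\F_\tau$ to a slice had a simple summand whose generic point lies in a smaller orbit $\cO$. Then $i^!\F_\tau\to i^*\F_\tau$ would be nonzero on cohomology sheaves along $\cO$. By Lemma \ref{pure}, one of its components would be an isomorphism of shifted irreducible local systems. That local system would split off from $\F_\tau|_U$, for an open union of orbits $U$ in which $\cO$ is closed. This contradicts indecomposability.
\end{proof}

\section{Duality}\label{secDual}

\subsection{The Modules Attached to Orbits}
Let $\mu(\tau)$ be the dominant coweight with $\cO_\tau\subset L^{\mu(\tau)}$, and put $d(\tau)=|\mu(\tau)|/2$. Our goal is to prove $d(\tau)=\|\tau\|$.

Let $\E$ be an irreducible twisted local system on an orbit $\cO\subset L^\mu$ with standard point $x$. Apply Definition \ref{stalkmodule} to $A_x$. The element $a$ then has $\mathfrak t$-component $\mu/2$. Since $A_x$ is central in $C_x\times A_x$, the localized stalk decomposes functorially according to the local systems on $\cO$. Let $M(\cO,\E)$ be the module defined by the multiplicity space of $\E$. By Lemma \ref{pure},
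\begin{equation}\label{stalks}
[M(\cO,\E):\tau]=\sum_i\,[\mathcal H^i(\F_\tau)|_\cO:\E].
\end{equation}
This module has infinitesimal character $\mu/2$. The sign in Proposition \ref{rotation} does not matter, because $\mu$ is conjugate to $-\mu$. Being admissible, the module has finite length.

\begin{lemma}\label{triangular}
If $\tau$ occurs in $M(\cO,\E)$, then $d(\tau)\ge|\mu|/2$. Equality holds only if $(\cO_\tau,\E_\tau)=(\cO,\E)$. Moreover $\tau$ occurs exactly once in $M(\cO_\tau,\E_\tau)$.
\end{lemma}

\begin{proof}
By \eqref{stalks}, $\cO$ lies in the closure of $\cO_\tau$, so $\mu\le\mu(\tau)$. If the norms agree then $\mu=\mu(\tau)$, and $\cO=\cO_\tau$ because orbits are closed in $\X\cap L^\mu$. The rest follows from Theorem \ref{mainA}(c).
\end{proof}

\subsection{Comparison of Norms}
We first compare the two norms up to a bounded error. We then remove the error by moving far out along a ray.

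\begin{lemma}\label{bounded}
The difference $d(\tau)-\|\tau\|$ is bounded above.
\end{lemma}

\begin{proof}
Let $\eta$ be a highest weight of $\tau$. On a fundamental Cartan subalgebra, choose a $\theta$-stable positive system that is compatible with the one for $\mathfrak k$ and makes $\eta$ dominant. Choose a dominant $\lambda\in X$ at bounded distance from $\eta$. The highest weight vector of $V_\lambda$ generates a $\mathfrak k$-type whose highest weight is the restriction $\lambda_c$ of $\lambda$. The product $\tau\otimes V_\lambda^*$ contains the $\mathfrak k$-type of extremal weight $\eta-\lambda_c$ (the Parthasarathy--Ranga Rao--Varadarajan component). Hence $\tau\subset\delta\otimes V_\lambda$, with $\delta$ in a fixed finite set of genuine $\tK$-types.

The support of $\F_\delta*\cS_\lambda$ lies in $L^{\le\mu(\delta)+\lambda-w_0\lambda}$. By Theorem \ref{mainA}(a), $d(\tau)\le d(\delta)+|\lambda|$. Finally, $|\lambda|-\|\tau\|$ is bounded.
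\end{proof}

\begin{lemma}\label{ray}
Let $\mu=\mu(\tau)$ and $\lambda=k\mu$, with $k$ positive and even. Then some $\tau'\subset\tau\otimes V_\lambda$ has $\mu(\tau')=(2k+1)\mu$.
\end{lemma}

\begin{proof}
We have $\lambda\in X$ and $-w_0\lambda=\lambda$, so $\F_\tau*\cS_\lambda$ is supported in $L^{\le\mu+2\lambda}$. Let $x=t^\mu n$ be a standard point of $\cO_\tau$, and put
\[
x'=x\cdot t^{-\lambda}=\lambda(-1)\,t^{\mu+2\lambda}n\in L^{\mu+2\lambda}.
\]
A point of the convolution fiber over $x'$ gives a factorization $x'=\bar g^{-1}yg$ in $L^{\le\lambda}L^{\le\mu}L^{\le\lambda}$. The convolution map for affine Schubert varieties is an isomorphism over the open stratum, so $L^+g$ is unique. Hence the stalk of $\F_\tau*\cS_\lambda$ at $x'$ is a shift of $(\F_\tau)_x$, and is nonzero. Now apply Theorem \ref{mainA}(a).
\end{proof}

\begin{proposition}\label{norms}
We have $d(\tau)\le\|\tau\|$ for every genuine $\tau$.
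\end{proposition}

\begin{proof}
Suppose $d(\tau)>\|\tau\|$, so that $\mu=\mu(\tau)\ne0$. Choose $\tau'$ by Lemma \ref{ray}, and put $\xi=(k+\frac12)\mu$. By \eqref{lipschitz},
\[
\|\tau'\|\le\|\tau\|+k|\mu|<|\xi| .
\]
Let $\pi$ be the composition factor of $M(\cO_{\tau'},\E_{\tau'})$ containing $\tau'$, and let $\delta$ be a lowest $\tK$-type of $\pi$. Then $\|\delta\|<|\xi|$, while $d(\delta)\ge|\xi|$ by Lemma \ref{triangular}.

The infinitesimal character of $\pi$ is $\xi$. By Theorem \ref{vogan}, $\|\delta\|$ is the length of the $\theta$-fixed part of a conjugate of $\xi$, on one of finitely many Cartan subalgebras. The ratio $\|\delta\|/|\xi|$ thus lies in a finite set independent of $k$. Being less than one, it is at most $1-\epsilon$ for a fixed $\epsilon>0$. Then $d(\delta)-\|\delta\|\ge\epsilon|\xi|$, which contradicts Lemma \ref{bounded} for large $k$.
\end{proof}

\subsection{Multiplicity Duality}

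\begin{proof}[Proof of Theorem \ref{mainB}]
Let $\pi$ be any composition factor of a module $M(\cO,\E)$ with $\cO\subset L^\mu$, and let $\delta$ be a lowest $\tK$-type of $\pi$. Lemma \ref{triangular}, Proposition \ref{norms} and Theorem \ref{vogan} give, in turn,
\[
|\mu|/2\le d(\delta)\le\|\delta\|\le|\mu|/2 .
\]
So equality holds throughout. The parameter $\nu$ of $\pi$ is real, and the last equality forces it to vanish. Hence $\pi=I(\delta)$ and $\lambda_a(\delta)=\mu/2$. The first equality gives $(\cO,\E)=(\cO_\delta,\E_\delta)$.

Thus $M(\cO,\E)=0$ unless the pair is attached to some $\delta$. In that case $\delta$ is unique, occurs in every composition factor, and has multiplicity one. Therefore $M(\cO_\delta,\E_\delta)=I(\delta)$, and \eqref{stalks} is the asserted formula. All morphisms between the $\F_\tau$ have even degree, so the even and odd parts of the stalks define complementary submodules of $I(\delta)$. One of them vanishes.
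\end{proof}

\begin{example}
Let $\check G=SL_2$, so that $\tG=Mp(2,\mathbb R)$. The genuine $\tK$-types are the elements of $\mathbb Z+\frac12$, and we choose signs so that $\tau_0=\frac12$. There are two closed orbits, through $1$ and $-1$, and one orbit through
\[
x_k=\begin{pmatrix}0&t^k\\-t^{-k}&0\end{pmatrix}
\]
for each odd $k>0$. The closed orbits correspond to the principal series $I(\pm\frac12)$, with $\tK$-types $\pm\frac12+2\mathbb Z$. The orbit of $x_k$ carries two twisted local systems. They correspond to the two genuine discrete series of infinitesimal character $k/2$, with lowest $\tK$-types $\pm(1+k/2)$.

For the standard representation $V$ we have $\F_V=\F_{3/2}\oplus\F_{-1/2}$. Its stalks can be read from the part of the convolution fiber that lies in the open stratum, on which $\cS_V$ is a local system of rank one.
\[
\begin{array}{|c|c|c|c|}
\hline
\text{point}&\text{fiber}&\text{stalk dimension}&\text{multiplicities of }\tfrac32,\ -\tfrac12\\
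\hline
1&\emptyset&0&0,\ 0\ \text{ in }I(\tfrac12)\\
-1&\mathbb P^1&2&1,\ 1\ \text{ in }I(-\tfrac12)\\
x_1&\text{a point}&1&1,\ 0\ \text{ in }I(\tfrac32)\oplus I(-\tfrac32)\\
\hline
\end{array}
\]
In each row the stalk dimension is the sum of the two multiplicities, in agreement with Theorem \ref{mainB}.
\end{example}

\end{document}
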